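\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Kac--Moody monopoles and hyperk\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{other}[lemma]{Theorem}
\newtheorem{thm}{Theorem}
\def\qed{\hfill\nobreak$\Box$\par\smallskip}
\newcommand{\C}{{\bf C}}
\newcommand{\M}{{\cal M}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\reg}{{\rm reg}}

\begin{document}
\maketitle

\begin{abstract}
We construct a hyperk\"ahler metric on the Coulomb branch of every quiver
gauge theory. These spaces extend the moduli spaces of monopoles and periodic
instantons from compact groups and loop groups to all symmetric Kac--Moody
groups. The main step is to show that every conical symplectic variety is a
hyperk\"ahler cone.
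\end{abstract}

\section{Introduction}

A monopole on ${\bf R}^3$ is a solution of the Bogomolny equation
\[ *F_A=d_A\Phi .\]
The equation is the vanishing of a hyperk\"ahler moment map, so the moduli
spaces of monopoles carry hyperk\"ahler metrics. As complex manifolds they are
spaces of based holomorphic maps from $S^2$ to a flag manifold \cite{Don,Jar}.

Garland and Murray \cite{GM} recognised an instanton on $S^1\times{\bf R}^3$
as a monopole for a loop group, and predicted the same description with an
orbit of the loop group as the target. Norbury \cite{Nor} constructed the
periodic instanton that belongs to such a map. Loop groups are the affine
Kac--Moody groups, and one would like to continue to Kac--Moody groups of
indefinite type. There the Bogomolny equation has no known interpretation on a
finite-dimensional manifold, and gauge theory has not supplied a metric.

There is nevertheless a good candidate for the moduli space. Seiberg and Witten
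\cite{SW} studied the Coulomb branch of a supersymmetric gauge theory in three
dimensions, a space which physics predicts to be hyperk\"ahler. Braverman,
Finkelberg and Nakajima \cite{BFN1} defined it as an affine variety with a
holomorphic symplectic form. The theory attached to a simply-laced Dynkin
diagram gives the moduli space of monopoles. An affine diagram gives a partial
compactification of the space of holomorphic spheres in the generic orbit of
the loop group \cite{BFN2}; see also \cite{FR}. The Coulomb branch of an
arbitrary graph is therefore the natural space of monopoles for the Kac--Moody
group of that graph.

The definition in \cite{BFN1} does not produce a metric. Metrics have been
available when the Coulomb branch can be recognised as something else, such as
a toric hyperk\"ahler variety, a moduli space of monopoles or instantons, or a
bow variety \cite{NT}. Bielawski and Foscolo \cite{BiF} proposed a twistor
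construction, in which the existence of a complete metric is conjectural.
Theorem~\ref{th:coulomb} gives a metric for every graph.

The proof rests on Theorem~\ref{th:cone}, which puts a hyperk\"ahler metric on
every conical symplectic variety. The closest earlier work is that of Namikawa
and Odaka \cite{NO}. They obtain hyperk\"ahler cones from the singularities of
smoothable projective symplectic varieties, by combining metric tangent cones
with Poisson deformation theory, and they treat general singularities
conditionally on an extension of Donaldson--Sun theory. The idea of following
the symplectic form through a two-step degeneration is theirs. We will not
assume that there is a metric to begin with, nor that the variety lies in a
projective symplectic variety.

\section{Coulomb branches.}

Varieties are complex and normal. A form or vector field on $X$ means an
algebraic one on the smooth locus $X^{\reg}$, so the vector fields on
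$X=\Spec R$ are the derivations of $R$. A {\em volume form} is a nowhere
vanishing form of top degree. A {\em grading} is a diagonalisable derivation
with real eigenvalues, called weights. It is {\em positive} if every
non-constant eigenfunction has positive weight, and we then call $X$ a
{\em cone}. On a cone the functions and forms of each weight make up a
finite-dimensional space, and a volume form is unique up to a constant.

Let $G$ be a connected complex reductive group and $N$ a finite-dimensional
representation. We use the following properties of the Coulomb branch
$\M(G,N)$, which are proved in \cite{BFN1}.

\begin{itemize}
\item[(a)] It is an affine variety with a symplectic form $\sigma$ on its
smooth locus. By Bellamy \cite{Bel}, $\sigma$ extends holomorphically to a
resolution.
\item[(b)] It has an integral grading in which $\sigma$ has weight $2$. By the
monopole formula this grading is positive if
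\begin{equation}\label{eq:delta}
2\Delta(\lambda)=\sum_{\rho}|\rho(\lambda)|-2\sum_{\alpha>0}|\alpha(\lambda)|
\end{equation}
is positive for every non-zero coweight $\lambda$. Here $\rho$ runs over the
weights of $N$, with multiplicity, and $\alpha$ over the positive roots.
\item[(c)] The group $\pi_1(G)^{\wedge}={\rm Hom}(\pi_1G,\C^*)$ acts,
preserving $\sigma$ and the grading. The action of its identity component is
Hamiltonian.
\item[(d)] Products of theories give products of varieties. For a torus $A$
with dual $A^{\vee}$ we have $\M(A,0)=T^*A^{\vee}$. If $G\to G'$ is an isogeny
and $N$ is a representation of $G'$, then $\M(G,N)$ is the quotient of
$\M(G',N)$ by the finite kernel of $\pi_1(G')^{\wedge}\to\pi_1(G)^{\wedge}$.
\end{itemize}

A quiver with dimension vectors $v,w$ gives $G=\prod_i GL(v_i)$ and
\[ N=\bigoplus_{i\to j}{\rm Hom}(\C^{v_i},\C^{v_j})\oplus
\bigoplus_i{\rm Hom}(\C^{w_i},\C^{v_i}).\]
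Monopoles correspond to $w=0$, with $v$ as the charge.

\begin{thm}\label{th:coulomb}
Suppose that every simple factor of $G$ has type $A$, and let $N$ be any
representation. The smooth locus of $\M(G,N)$ carries a hyperk\"ahler metric
with holomorphic symplectic form $\sigma$. Every path of finite length in this
metric has compact closure in $\M(G,N)$.
\end{thm}

Thus the metric is complete except at the singular points of the variety. The
theorem applies to every quiver, with loops and multiple edges allowed, and
there is no positivity assumption on (\ref{eq:delta}). The construction has a
length parameter for each simple factor of $G$ and flat metrics for the centre.
These play the part of the masses of the monopoles.

\subsection{Symplectic cones.}

A {\em conical symplectic variety} is a cone $(X,\epsilon)$ with integer
weights, together with a symplectic form $\sigma$ that is homogeneous of
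positive weight and extends holomorphically to a resolution. We write
$\dim X=m=2n$. Such a variety has rational Gorenstein singularities \cite{Bea},
so it is klt, and $\Omega=\sigma^n$ is a volume form.

A {\em cone metric} with Reeb field a positive grading $\xi$ is a K\"ahler
metric $dr^2+r^2g_S$ on $X^{\reg}$ with the following two properties. The
$(1,0)$ part of $r\partial_r$ is $\xi$. The function $r$ is comparable to
$\sum|z_i|^{1/w_i}$, where the $z_i$ are generators of $R$ of weights $w_i$.
Then $r^2$ is a K\"ahler potential, and it extends to a locally bounded
plurisubharmonic function on $X$. If the vertex is a smooth point we leave it
out until the end of Section~\ref{sec:cons}.

\begin{thm}\label{th:cone}
Let $(X,\epsilon,\sigma)$ be a conical symplectic variety, and let $K$ be a
compact group of automorphisms preserving $\epsilon$ and $\sigma$. Then $X$ has
a $K$-invariant hyperk\"ahler cone metric with holomorphic symplectic form
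$\sigma$. Its Reeb field is a multiple of $\epsilon$ if no non-zero
$K$-invariant function has the same weight as $\sigma$.
\end{thm}

By (a) and (b), this applies to the Coulomb branch of any reductive group when
(\ref{eq:delta}) is positive. In particular it applies to the Moore--Tachikawa
varieties \cite{MT} of $SL(k)$ with three or more punctures, which are the
Coulomb branches of star-shaped quivers \cite{BFN3}.

\subsection{Legs.}\label{sec:legs}

A monopole moduli space is not a cone. We will make it into one by attaching
legs to the quiver, and remove them afterwards.

Write the adjoint group of $G$ as $\prod_i PGL(k_i)$. A {\em leg} for $GL(k)$
is the representation $\bigoplus_{j<k}{\rm Hom}(\C^j,\C^{j+1})$ of
$\prod_{j\leq k}GL(j)$. Three legs with the factor $GL(k_i)$ in common give a
representation $N_i$ of
\[ G_i=\Big(GL(k_i)\times\prod_{j<k_i}GL(j)^3\Big)\Big/\C^*,\]
where $\C^*$ is the diagonal group of scalars. Let $\tilde G$ be the fibre
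product of $G$ and $\prod G_i$ over $\prod PGL(k_i)$. Put
$\tilde N=N\oplus\bigoplus N_i$ and $H=\prod SL(k_i)^3$.

\begin{prop}[Braverman, Finkelberg and Nakajima]\label{th:legs}
The variety $\M(\tilde G,\tilde N)$ has a Hamiltonian action of $H$ which
commutes with the grading and with $\pi_1(G)^{\wedge}$. If $\mu$ is the moment
map and $\Sigma\subset{\bf h}^*$ is a Kostant slice, there is a
$\pi_1(G)^{\wedge}$-equivariant symplectic isomorphism
\[ \mu^{-1}(\Sigma)\cong\M(G,N).\]
\end{prop}

This is the amputation of legs in \cite[\S\S2 and 5]{BFN3}. In the language of
that paper, each leg tensors the ring object of $(G,N)$ on the affine
Grassmannian with the regular sheaf. By the derived Satake equivalence
\cite{BeF}, Kostant reduction replaces the regular sheaf by the dualising
sheaf, which is the unit for this product.

\begin{lemma}\label{th:good}
If no non-trivial central torus of $G$ acts trivially on $N$, then
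$\M(\tilde G,\tilde N)$ is a conical symplectic variety.
\end{lemma}
{\em Proof.} Consider one leg, with coweights $\lambda^1,\ldots,\lambda^k$. For
real $t$ let $x_j$ be the number of entries of $\lambda^j$ greater than $t$,
and put $x_0=0$. The weights of the leg and the roots of
$GL(1),\ldots,GL(k-1)$ contribute to (\ref{eq:delta}) the integral over $t$ of
\[ \sum_{j<k}\big\{x_j(j+1-x_{j+1})+x_{j+1}(j-x_j)-2x_j(j-x_j)\big\}
=x_k(k-x_k)+\sum_{j\leq k}d_j(d_j-1),\]
where $d_j=x_j-x_{j-1}$. The first term on the right integrates to
$\sum_{p<q}|\lambda^k_p-\lambda^k_q|$ and the second is non-negative. There are
three legs on each simple factor. So for a coweight $\tilde\lambda$ of
$\tilde G$, with image $\lambda$ in $G$,
\[ 2\Delta(\tilde\lambda)\geq\sum_{\rho}|\rho(\lambda)|
+\sum_{\alpha>0}|\alpha(\lambda)|,\]
where the sums refer to $N$ and $G$. If the left side vanishes then
$\lambda=0$, by hypothesis. On each leg $x_k$ is then $0$ or $k$, and every
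$d_j$ is $0$ or $1$. So all the entries along the leg are equal, and
$\tilde\lambda=0$. \qed

\section{Degenerations and Ricci-flat cones.}

The plan for Theorem~\ref{th:cone} is as follows. A klt cone degenerates in two
steps to a cone with a Ricci-flat K\"ahler metric. A Bochner argument on that
cone restricts what can happen to $\sigma$ in the limit. We will use the
restriction to show that neither step changes the variety.

\subsection{Leading terms.}

Let $(X=\Spec R,\epsilon)$ be a cone of dimension $m$ with a volume form
$\Omega$. A {\em degeneration} of $X$ to $X'=\Spec R'$ is a decreasing
multiplicative real filtration of $R$ by $\epsilon$-graded subspaces, with an
isomorphism from the associated graded ring to a finitely generated normal
domain $R'$. The ring $R'$ inherits $\epsilon$, and it has a second grading $a$
that records the level in the filtration. A non-zero function $f$ has an
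{\em order} $v(f)$ and a {\em leading term} $\ini f\in R'$, and both extend to
rational functions.

Choose generators of $R'$ that are homogeneous for $\epsilon$ and $a$, and lift
them to $\epsilon$-homogeneous generators of $R$. Then $R=\C[z]/I$ and
$R'=\C[z]/\ini_aI$, where $\ini_a$ takes the terms of lowest weight.
Conversely, any weights on the $z_i$ give a degeneration, provided that the
initial ideal defines a normal variety.

Choose $x_1,\ldots,x_m\in R$ with algebraically independent leading terms, and
write a non-zero rational form as $\alpha=\sum\alpha_J\,d\log x_J$. Define
$v(\alpha)=\min v(\alpha_J)$, and define $\ini\alpha$ to be the sum of
$\ini(\alpha_J)\,d\log(\ini x)_J$ over those $J$ that attain the minimum. This
is a non-zero rational form on $X'$ of $a$-weight $v(\alpha)$.

\begin{lemma}\label{th:lead}
(i) The definition does not depend on the $x_i$. We have
$v(\alpha\wedge\beta)\geq v(\alpha)+v(\beta)$, with equality exactly when
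$\ini\alpha\wedge\ini\beta\neq0$, and in that case this product is the leading
term. Likewise $d$ and $\iota_{\epsilon}$ do not lower the order, and they
commute with taking leading terms when the result on $X'$ is non-zero.

(ii) The leading term of a form on $X$ is a form on $X'$, and the leading term
of a volume form is a volume form.

(iii) Let $e$ be a second system of weights on the $z_i$. For small $s>0$ we
have $\ini_{a+se}I=\ini_e\ini_aI$. If this ideal defines a normal variety, the
same identity holds for any given form.
\end{lemma}
{\em Proof.} Part (iii) for ideals is a standard property of initial ideals
\cite{Stu}. For a form, choose the $x_i$ among the $z_i$ so that they stay
independent on the last variety, and apply the identity to the numerators and
denominators of the $\alpha_J$.

If $a$ is irrational, replace it by a nearby rational point in the smallest
rational subspace containing it. This does not change the initial ideal, or the
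leading terms of finitely many given forms. So for (i) and (ii) we may assume
that $a$ is integral. The Rees algebra is then a flat family over the $t$-line,
with fibre $X$ for $t\neq0$ and fibre $X'$ at $t=0$. The relative form
$t^{-v(\alpha)}\alpha$ is regular and non-zero at the generic point of $X'$,
and its restriction there is $\ini\alpha$. This proves (i). On the smooth locus
of the family the relative form has no divisor of poles, so it is regular. If
$\alpha$ is a volume form it has no divisor of zeros either, and (ii) follows.
\qed

We define the order and leading term of a vector field $V$ by dividing those of
$\iota_V\Omega$ by those of $\Omega$. Since
$V(f)\Omega=df\wedge\iota_V\Omega$, a vector field of order zero preserves the
filtration and induces its leading term on $R'$.

\begin{lemma}\label{th:split}
Suppose that a vector field $D$ on $X$ commutes with $\epsilon$, preserves the
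filtration and induces $a$ on $R'$. Then $D$ is a grading, and taking leading
terms of its eigenfunctions gives an isomorphism $R\cong R'$ that carries $D$
to $a$. The image of a form $\alpha$ has $\ini\alpha$ as its component of
lowest $a$-weight.
\end{lemma}
{\em Proof.} Each weight space of $\epsilon$ is finite-dimensional, and $D$
acts on the successive quotients of its filtration by distinct real scalars. So
$D$ is diagonalisable and its eigenspaces split the filtration. The splitting
is multiplicative because $D$ is a derivation. \qed

\subsection{Stable degeneration.}

We quote the following results. They are all that we need to know about
K-stability.

\begin{other}[Blum, Collins, Li, Sz\'ekelyhidi, Wang, Xu, Zhuang]
\label{th:stable}
Let $X$ be a klt cone of dimension $m$ with integer weights and a volume form.

(i) There is a degeneration of $X$ to a klt variety $X_0$, invariant under all
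automorphisms of $X$ that fix the vertex, whose grading $\xi$ is positive and
makes $(X_0,\xi)$ K-semistable. It can be scaled so that the volume form of
$X_0$ has $\xi$-weight $m$.

(ii) The cone $(X_0,\xi)$ has a degeneration to a K-polystable klt cone
$(X_1,\xi)$.

(iii) The cone $X_1$ has a Ricci-flat cone metric $g$ with Reeb field $\xi$.
The metric can be chosen invariant under any given compact group of
automorphisms that commute with $\xi$.
\end{other}

In (i) the filtration comes from the valuation that minimises the normalised
volume at the vertex \cite{Blu,Xu,LX,XZ2}, and the invariance follows from its
uniqueness \cite{XZ1}. Part (ii) is in \cite{LWX}. Part (iii) is the
Yau--Tian--Donaldson theorem for cones \cite{CS,HL,Li}, together with the fact
that the isometries form a maximal compact subgroup of the automorphisms.

We also use the regularity theory for $g$. Its smoothness on $X_1^{\reg}$ is
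proved in \cite{Ngh}, following \cite[Appendix B]{BBEGZ}, by a Laplacian
estimate on a resolution with a logarithmic barrier along the exceptional
divisor. That estimate bounds $g$ above by a negative power of the equation of
the divisor. The volume form of $g$ is known, so there is also a lower bound.
Let $g_0$ be the Euclidean metric of an embedding. The two bounds say that, for
some non-zero homogeneous function $f$ vanishing on the singular locus,
\begin{equation}\label{eq:poly}
C^{-1}|f|\,g_0\leq g\leq C|f|^{-1}g_0\qquad\mbox{on }S=\{r=1\}\cap X_1^{\reg}.
\end{equation}

\subsection{A Bochner principle.}

For functions, the next result is the Lichnerowicz bound of \cite{GMSY}. There
is an analogue for compact klt varieties in \cite{GGK}.

\begin{prop}\label{th:boch}
Let $X_1$ be as above, with $m\geq2$. A non-zero $p$-form $\alpha$ of
$\xi$-weight $w$ has $w\geq p$. If $w=p$ then $\alpha$ is parallel.
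\end{prop}
{\em Proof.} The manifold $S$ is connected and has finite volume, but it is
incomplete. We first show that the maximum principle survives. Put
$\psi=\log|f|$ on $S$, and let $\Delta_S={\rm div}\,{\rm grad}$.

\begin{lemma}\label{th:liou}
A smooth non-negative subharmonic function $u$ on $S$ with $u\leq C-L\psi$, for
some constants $C,L\geq0$, is constant.
\end{lemma}
{\em Proof.} Let $b$ be the weight of $f$ and put $c=(2m-2)b$. In polar
coordinates the Poincar\'e--Lelong formula says that $\nu=\Delta_S\psi+c$ is a
positive measure carried by the zeros of $f$. We claim that
\begin{equation}\label{eq:mass}
\nu(S)=c\vol(S).
\end{equation}
Let $\omega$ be the K\"ahler form, and let $\zeta(r)$ have compact support in
$(0,\infty)$. The potential $r^2$ is locally bounded and plurisubharmonic on
the whole of $X_1$, so we may integrate by parts there \cite{Dem}:
\[ \int\zeta\,dd^c\log|f|\wedge\omega^{m-1}
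=\int\log|f|\,dd^c\zeta\wedge\omega^{m-1}.\]
Monge--Amp\`ere measures of bounded potentials put no mass on proper
subvarieties, so the singular locus contributes nothing on the right. The
measure on the left is the Monge--Amp\`ere measure of $r^2$ on the divisor of
$f$. The singular locus has codimension at least two in $X_1$, so it meets each
component of that divisor in a proper subvariety, and again it contributes
nothing. In polar coordinates the identity is now (\ref{eq:mass}).

Put $U_j=\max\{u+(L+1)\psi,-j\}$. Since $f$ vanishes on the singular locus,
$U_j$ is constant outside a compact subset of $S$. Hence
$\Delta_SU_j+(L+1)c$ is a positive measure of total mass $(L+1)c\vol(S)$. As
$j\to\infty$ these measures converge weakly on $S$ to $\Delta_Su+(L+1)\nu$.
Therefore
\[ \int_S\Delta_Su+(L+1)\nu(S)\leq(L+1)c\vol(S),\]
and (\ref{eq:mass}) shows that $u$ is harmonic. The function $\log(1+e^u)$
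satisfies the same hypotheses, so it is harmonic too. This forces $du=0$. \qed

Suppose that $w\leq p$. Since the metric is Ricci-flat, $\log|\alpha|$ is
subharmonic on $X_1^{\reg}$. Also $|\alpha|$ is homogeneous of degree $w-p$ in
$r$. So
\begin{equation}\label{eq:link}
\Delta_S\log|\alpha|\geq(2m-2)(p-w)\geq0,
\end{equation}
and $u=\log(1+|\alpha|^2)$ is subharmonic on $S$. For large $j$ the form
$f^j\alpha$ is the restriction of a polynomial form on the ambient space.
By (\ref{eq:poly}), $u$ therefore has the growth required in
Lemma~\ref{th:liou}, and so $|\alpha|$ is constant on $S$. Now (\ref{eq:link})
gives $w=p$. Thus $|\alpha|$ is constant on $X_1^{\reg}$, and the Bochner
formula $\Delta|\alpha|^2=2|\nabla\alpha|^2$ gives $\nabla\alpha=0$. \qed

\section{Construction}\label{sec:cons}

In this section we prove Theorem~\ref{th:cone}. For any degeneration of $X$,
Lemma~\ref{th:lead} gives
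\begin{equation}\label{eq:pfaff}
v(\Omega)\geq n\,v(\sigma),
\end{equation}
where $\Omega=\sigma^n$. Equality holds exactly when
$(\ini\sigma)^n=\ini\Omega$, that is, when $\ini\sigma$ is symplectic.

\subsection{Semistability.}

Conical symplectic varieties are rigid, by a theorem of Namikawa \cite{Nam}.
For degenerations there is a direct argument.

\begin{lemma}\label{th:ham}
Let $(X,\epsilon)$ be a cone with a symplectic form $\sigma$ of weight $l>0$.
Consider a degeneration to $X'$ for which $\sigma'=\ini\sigma$ is symplectic,
and put $c=v(\sigma)$. Then there is an isomorphism
$(X,\epsilon,\sigma)\cong(X',\epsilon,\sigma')$ under which
\[ a=V+(c/l)\,\epsilon,\]
where $V$ is the Hamiltonian vector field of a function $h$ of weight $l$. If a
compact group preserves $\epsilon$, $\sigma$ and the filtration, then $h$ can
be taken invariant.
\end{lemma}
{\em Proof.} The vector field $\eta=a-(c/l)\epsilon$ on $X'$ preserves
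$\sigma'$. So $\iota_{\eta}\sigma'$ is closed, of $\epsilon$-weight $l$ and
$a$-weight $c$. By Cartan's formula it equals $dh'$, where
$h'=\iota_{\epsilon}\iota_{\eta}\sigma'/l$. If $h'=0$ take $h=0$. Otherwise
choose $h\in R$ of weight $l$ with $\ini h=h'$. The function $h'$ is invariant
under the compact group, so we may average $h$.

The Hamiltonian vector field of $h$ satisfies
$\iota_V\Omega=n\,dh\wedge\sigma^{n-1}$. By Lemma~\ref{th:lead}, if $h\neq0$
then $V$ has order zero and leading term $\eta$. Apply Lemma~\ref{th:split} to
$D=V+(c/l)\epsilon$. The form $\sigma$ has $D$-weight $c$, so it is carried to
$\sigma'$. \qed

\begin{prop}\label{th:semi}
Under the hypotheses of Theorem~\ref{th:cone} there is a $K$-invariant positive
grading $\xi$ of $X$ such that $(X,\xi)$ is K-semistable and $\sigma$ has
$\xi$-weight $2$. The last statement of Theorem~\ref{th:cone} holds for $\xi$.
\end{prop}
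{\em Proof.} Take the degeneration to $X_0$ in Theorem~\ref{th:stable}(i), for
which $v(\Omega)=2n$. By (\ref{eq:pfaff}), the form $\sigma_0=\ini\sigma$ has
$\xi$-weight $v(\sigma)\leq2$.

Now degenerate $(X_0,\xi)$ to $(X_1,\xi)$. The leading term of $\sigma_0$ is a
non-zero $2$-form on $X_1$, and it still has $\xi$-weight $v(\sigma)$.
Proposition~\ref{th:boch} gives $v(\sigma)\geq2$. So equality holds in
(\ref{eq:pfaff}), and $\sigma_0$ is symplectic. Lemma~\ref{th:ham} identifies
$X$ with $X_0$, and it expresses $\xi$ as the sum of a multiple of $\epsilon$
and the Hamiltonian vector field of a $K$-invariant function with the same
weight as $\sigma$. \qed

\subsection{Polystability.}

From now on we regard $X$ as a cone for $\xi$. The second degeneration is more
delicate than the first, because $X_1$ may be locally a product and the leading
term of $\sigma$ may see only one factor. We will correct the degeneration by
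rescaling that factor.

\begin{prop}\label{th:poly}
There is an isomorphism $(X,\xi)\cong(X_1,\xi)$.
\end{prop}
{\em Proof.} Write $X_1=\Spec R_1$. Among all degenerations of $(X,\xi)$ to
$(X_1,\xi)$, choose one for which $\sigma_1=\ini\sigma$ has the greatest
generic rank, say $2k$. Let $a$ be its grading and put $\Omega_1=\ini\Omega$.
If $k=n$ then $\sigma_1$ is symplectic and we are done, by Lemma~\ref{th:ham}.
We suppose that $k<n$ and derive a contradiction.

Choose the Ricci-flat metric on $X_1$ to be invariant under the compact torus
generated by $ia$. The form $\sigma_1$ has weight $2$, so it is parallel. Hence
there is a parallel orthogonal splitting
\[ TX_1^{\reg}=T'\oplus T'',\qquad T''=\ker\sigma_1,\]
with projections $P',P''$. Put $E=P'\xi$.

\begin{lemma}\label{th:euler}
The vector field $E$ is a grading of $R_1$ with non-negative weights, and it
commutes with $\xi$ and $a$. A parallel form with $j$ indices in $T'$ and the
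rest in $T''$ has $E$-weight $j$.
\end{lemma}
{\em Proof.} The field $E$ is holomorphic and commutes with $\xi$. Homogeneous
holomorphic functions and forms on a cone are algebraic, so $E$ is a derivation
of $R_1$ and its flow is complete. The torus generated by $ia$ preserves the
metric and rescales $\sigma_1$, so it preserves $E$. Since $\nabla\xi$ is the
identity we have $\nabla E=P'$, which gives the statement about parallel forms.

Let $J$ be the complex structure. The real vector field $JP'(r\partial_r)$
preserves $r$. Its flow therefore preserves the norm $\sup_S|\cdot|$ on each
weight space of $\xi$, and so $E$ is diagonalisable with real eigenvalues. The
flow of $-P'(r\partial_r)$ does not increase $r$, so the eigenvalues are
non-negative. \qed

Write $\Omega_1=\sigma_1^k\wedge\Omega''$, where $\Omega''$ is a parallel form
of top degree on $T''$. The forms $\sigma_1$, $\Omega_1$ and $\Omega''$ have
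$E$-weights $2$, $2k$ and $0$. Let $B\subset R_1$ be the subring of $E$-weight
zero, and let $q:X_1\to\Spec B$ be the quotient map.

\begin{lemma}\label{th:desc}
There is a form $\beta$ on $\Spec B$ with $q^*\beta=\Omega''$. Its pull-back
under a dominant morphism from any variety is regular on the smooth locus.
\end{lemma}
{\em Proof.} The varieties $X_1$ and $\Spec B$ have rational singularities, the
latter by Boutot's theorem \cite{Bou}. Kebekus and Schnell \cite{KS} show that
forms have a functorial pull-back under arbitrary morphisms between such
varieties, extending the usual one. This gives the second statement.

Choose an integral grading $E^{\circ}$ in the torus generated by $E$, close to
the ray of $E$. It has non-negative weights and invariant subring $B$, and it
preserves $\Omega''$. Its action extends to a morphism $\C\times X_1\to X_1$.
At $t=0$ this morphism is $i\circ q$, where $i:\Spec B\to X_1$ is the inclusion
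of the fixed locus. Over $t\neq0$ the pull-back of $\Omega''$ is
\[ \Omega''+\frac{dt}{t}\wedge\iota_{E^{\circ}}\Omega''.\]
This is regular at $t=0$, so the second term vanishes. Restricting to $t=0$
gives $\Omega''=q^*i^*\Omega''$. \qed

Say that a real number $s$ is {\em attained} if some degeneration of $X$ to
$X_1$ has grading $a+sE$ and has $\ini\sigma=\sigma_1$. Thus $0$ is attained.
Let $c_1$ and $c_2$ be the $a$-weights of $\Omega_1$ and $\sigma_1$. If $s$ is
attained then (\ref{eq:pfaff}) reads
\[ c_1+2ks\geq n(c_2+2s).\]
Since $k<n$, the attained values are bounded above.

Fix generators $z_i$ of $R_1$ that are homogeneous for $\xi$, $a$ and $E$, and
write $e=(e_i)$ for their $E$-weights. Let $I_1$ be the ideal of relations, and
suppose that it is generated in $\xi$-weights at most $d$. Call $s$
{\em critical} if $a+sE$ has the same weight on two joint eigenvectors of $a$
and $E$ that have different $E$-weights, these being either monomials of
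$\xi$-weight at most $d$, or $2$-forms on $X_1$ of $\xi$-weight $2$. There are
only finitely many critical values. The following lemma therefore gives the
contradiction.

\begin{lemma}\label{th:wall}
If $s_0$ is attained, then some critical value $s_1>s_0$ is attained.
\end{lemma}
{\em Proof.} Take a degeneration that attains $s_0$ and lift the $z_i$, so that
$R=\C[z]/I$. The ideal $I_1$ and the form $\sigma_1$ are $E$-homogeneous. By
Lemma~\ref{th:lead}(iii), the identities
\begin{equation}\label{eq:stay}
\ini_{a+se}I=I_1,\qquad\ini_{a+se}\sigma=\sigma_1
\end{equation}
hold on an interval $s_0\leq s<s_1$. Take the largest such interval. It is
bounded, because the attained values are bounded above.

Put $I_2=\ini_{a+s_1e}I$ and $R_2=\C[z]/I_2$. Comparing with slightly smaller
$s$ gives $\ini_{-e}I_2=I_1$. So $R_2$ has a filtration whose graded ring is
$R_1$, and it is therefore a normal domain. We have two degenerations,
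\[ X\ \leadsto\ X_2=\Spec R_2\ \leadsto\ X_1,\]
with gradings $a+s_1e$ and $-E$. Let $\sigma_2$ and $\Omega_2$ be the leading
terms on $X_2$ of $\sigma$ and $\Omega$. In the second degeneration $\sigma_2$
has leading term $\sigma_1$, and we scale $\Omega_2$ so that it has leading
term $\Omega_1$.

Suppose that $s_1$ is not critical. Then $I_2$ is $e$-homogeneous in
$\xi$-weights at most $d$, so it contains $I_1$. The two ideals have the same
Hilbert function, so $I_2=I_1$. The form $\sigma_2$ is then $E$-homogeneous,
and so equals $\sigma_1$. Hence (\ref{eq:stay}) holds at $s_1$ and slightly
beyond it, contrary to the choice of $s_1$. Thus $s_1$ is critical, and it
remains to show that it is attained.

All the $e_i$ are non-negative. The $z_i$ with $e_i=0$ therefore generate a
subring of $R_2$ which is mapped isomorphically to $B$ by taking leading terms.
Let $q_2:X_2\to\Spec B$ be the resulting map. By Lemma~\ref{th:desc},
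$q_2^*\beta$ is a form on $X_2$, and its leading term is $\Omega''$. Define a
vector field $D$ on $X_2$ by
\begin{equation}\label{eq:lift}
\iota_D\Omega_2=k\,\iota_{\xi}\sigma_2\wedge\sigma_2^{k-1}\wedge q_2^*\beta .
\end{equation}
It is regular because $\Omega_2$ is a volume form. On $X_1$ we have
$\iota_{\xi}\sigma_1=\iota_E\sigma_1$ and $\iota_E\Omega''=0$. So the leading
term of the right side of (\ref{eq:lift}) is
\[ k\,\iota_E\sigma_1\wedge\sigma_1^{k-1}\wedge\Omega''=\iota_E\Omega_1 .\]
Thus $D$ has order zero and leading term $E$. Every form in (\ref{eq:lift}) is
homogeneous for $\xi$ and for $a+s_1e$, so $D$ commutes with both gradings.

Apply Lemma~\ref{th:split} to $-D$. It gives an isomorphism $X_2\cong X_1$
which respects $\xi$, carries $a+s_1e$ to $a+s_1E$ and $D$ to $E$, and is the
identity on $B$. It carries $\Omega_2$ to $\Omega_1$, because volume forms are
unique up to a constant. We now have a degeneration of $X$ to $X_1$ with
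grading $a+s_1E$, and we must identify its leading form $\sigma_2$.

This form has $\xi$-weight $2$, so it is parallel. Its component of highest
$E$-weight is $\sigma_1$. By Lemma~\ref{th:euler},
\[ \sigma_2=\sigma_1+\theta+\gamma,\]
where $\theta$ is a parallel form with one index in each of $T'$ and $T''$, and
$\gamma$ is a parallel form on $T''$. The wedge product with $\Omega''$ kills
every form that has an index in $T''$. So (\ref{eq:lift}) becomes
\[ \iota_E\Omega_1=k\,(\iota_E\sigma_1+\iota_{\xi-E}\theta)
\wedge\sigma_1^{k-1}\wedge\Omega''.\]
As $\sigma_1$ is non-degenerate on $T'$, this says that
$\iota_{\xi-E}\theta=0$. Differentiating and using $\nabla(\xi-E)=P''$ gives
$\theta=0$. The rank of $\sigma_2$ is now $2k$ plus the rank of $\gamma$. We
chose $k$ to be maximal, so $\gamma=0$. Hence $\sigma_2=\sigma_1$, and $s_1$ is
attained. \qed

This completes the proof of Proposition~\ref{th:poly}. \qed

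{\em Proof of Theorem~\ref{th:cone}.} By Propositions~\ref{th:semi} and
\ref{th:poly} and Theorem~\ref{th:stable}(iii), $X$ has a $K$-invariant
Ricci-flat cone metric $g$ with Reeb field $\xi$. The form $\sigma$ has weight
$2$, so it is parallel.

Define $A$ by ${\rm Re}\,\sigma=g(A\,\cdot,\cdot)$. This endomorphism is
parallel, skew and invertible, and it anticommutes with the complex structure.
Put $|A|=(-A^2)^{1/2}$ and $g'=g(|A|\,\cdot,\cdot)$. Then $A|A|^{-1}$ is a
second parallel complex structure, and $g'$ is hyperk\"ahler with holomorphic
symplectic form $\sigma$. The metric $g'$ is $K$-invariant and has the same
Levi-Civita connection as $g$. So it is a cone metric with the same Reeb field,
and its radius function is comparable to $r$.

Finally, suppose that the vertex is a smooth point. Then $X=\C^m$, with
homogeneous coordinates whose weights add up to $m$. By
Proposition~\ref{th:boch} each coordinate has weight one and a parallel
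differential. So the metric is flat and extends over the vertex. \qed

\section{Removing the legs}

In this section we prove Theorem~\ref{th:coulomb}. The legs are removed by a
hyperk\"ahler quotient, using solutions of Nahm's equations on an interval with
a regular pole at one end.

\begin{other}[Bielawski \cite{Bie}]\label{th:slice}
Let $H$ be a complex semisimple group with compact form $K_H$ and Kostant slice
$\Sigma$. Nahm's equations on an interval of any positive length give a
complete $K_H$-invariant hyperk\"ahler metric on $H\times\Sigma$.

Let $M$ be a hyperk\"ahler manifold with a tri-Hamiltonian action of $K_H$
that extends to a holomorphic action of $H$, with complex moment map $\mu$.
Suppose that $M$ has a $K_H$-invariant K\"ahler potential that is bounded
below. Then the map $(x,h,s)\mapsto h^{-1}x$ identifies the hyperk\"ahler
quotient of $M\times(H\times\Sigma)$ by $K_H$ with the holomorphic symplectic
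manifold $\mu^{-1}(\Sigma)$.
\end{other}

The length can be chosen separately for each simple factor of $H$.

\begin{prop}\label{th:main}
Theorem~\ref{th:coulomb} holds if no non-trivial central torus of $G$ acts
trivially on $N$. The metric is then invariant under
${\rm Hom}(\pi_1G,U(1))$.
\end{prop}
{\em Proof.} Put $X=\M(\tilde G,\tilde N)$, as in Section~\ref{sec:legs}. By
Lemma~\ref{th:good} and Theorem~\ref{th:cone}, it has a hyperk\"ahler cone
metric that is invariant under
\[ K=K_H\times{\rm Hom}(\pi_1G,U(1)).\]
The invariant potential $r^2$ provides the real moment maps. Along a path of
finite length $r$ stays bounded, so the path has compact closure in $X$.

First we introduce the parameters for the centre. Let $T$ be the identity
component of $\pi_1(G)^{\wedge}$, with compact form $T_c$. An inner product on
the Lie algebra of $T_c$ gives $T^*T$ a complete flat hyperk\"ahler metric. Its
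K\"ahler potential is a positive definite quadratic function of $\log|t|$ and
of the fibre coordinates.

The torus $T$ acts freely on the zero set of the complex moment map in
$X^{\reg}\times T^*T$, and the quotient is $(X^{\reg},\sigma)$. On each orbit
the total potential is a strictly convex function on $T/T_c$. It is proper,
because $r^2\geq0$. So each orbit meets the zero set of the real moment map in
exactly one orbit of $T_c$. The hyperk\"ahler quotient by $T_c$ is therefore
$(X^{\reg},\sigma)$ with a new $K$-invariant metric. The minimum of the total
potential on each orbit is an invariant non-negative K\"ahler potential for
this metric.

Now apply Theorem~\ref{th:slice} to $X^{\reg}$ with the new metric. The action
map $H\times\Sigma\to{\bf h}^*$ is smooth, and hence so is its base change
$H\times\mu^{-1}(\Sigma)\to X$. It follows that the smooth locus of
$\mu^{-1}(\Sigma)$ is $\mu^{-1}(\Sigma)\cap X^{\reg}$. By
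Proposition~\ref{th:legs} we obtain a hyperk\"ahler metric on
$\M(G,N)^{\reg}$ with holomorphic symplectic form $\sigma$. The group
${\rm Hom}(\pi_1G,U(1))$ commutes with both quotients, so it acts by
isometries.

A path of finite length in $\M(G,N)^{\reg}$ lifts horizontally to a path of the
same length in
\[ X^{\reg}\times T^*T\times(H\times\Sigma).\]
The last two factors are complete, so the lift has compact closure in
$X\times T^*T\times(H\times\Sigma)$. The quotient map extends continuously to
this space, as a map to $X$, and $\mu^{-1}(\Sigma)$ is closed in $X$. So the
original path has compact closure in $\M(G,N)$. \qed

{\em Proof of Theorem~\ref{th:coulomb}.} Let $Z$ be the largest central torus
of $G$ that acts trivially on $N$. Choose a quotient torus $G\to A$ for which
$Z\to A$ is an isogeny. Then $G\to G/Z\times A$ is an isogeny, and by (d)
\[ \M(G,N)=\big(\M(G/Z,N)\times T^*A^{\vee}\big)/\Gamma\]
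for a finite subgroup $\Gamma$ of $\pi_1(G/Z)^{\wedge}\times A^{\vee}$. Since
$Z$ is connected, $\pi_1G\to\pi_1(G/Z)$ is surjective. So $\Gamma$ injects into
$A^{\vee}$, and it acts freely by translations on $T^*A^{\vee}$.

Give the first factor the metric of Proposition~\ref{th:main} and the second a
flat metric. The product metric is $\Gamma$-invariant, and it descends to a
metric with the required properties. \qed

\section{Asymptotics}

Theorem~\ref{th:coulomb} is an existence theorem, and we have not determined
the metric at infinity. When the constituent monopoles are far apart, one
expects it to approach a toric hyperk\"ahler metric of Gibbons--Manton type,
whose coefficients are given by the generalised Cartan matrix and the masses.
For finite and affine diagrams one also expects it to equal the $L^2$ metric on
monopoles and periodic instantons, for suitable values of the parameters. We
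have proved neither statement. The second would require a uniqueness theorem
for complete families of twistor lines.

The restriction to factors of type $A$ enters only through
Section~\ref{sec:legs}, where it lets us realise the legs as gauge theories and
so apply Bellamy's theorem. For other groups the regular sheaf still defines a
substitute for $\M(\tilde G,\tilde N)$. If that substitute is a conical
symplectic variety, the same argument gives a metric.

Finally, we have constructed the metric on the moduli space without
constructing the monopoles. It remains to find solutions of the Bogomolny
equation, with values in a completion of an indefinite Kac--Moody algebra,
that these spaces parametrise.

\end{document}
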